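\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremL}{Theorem}
\renewcommand{\thetheoremL}{\Alph{theoremL}}
\newtheorem{corollaryL}[theoremL]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Int}{\operatorname{int}}

\title{Topological mapping class groups of 4-manifolds with finite fundamental group are finitely presented}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
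\maketitle

\begin{abstract}
We show that the topological mapping class group of every closed oriented $4$-manifold with finite fundamental group is finitely presented. The proof rests on a structure theorem, valid for all good fundamental groups, for the mapping classes that become trivial after stabilisation. These include the classes that produce knotted spanning $3$-disks for the unknot.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M$ be a compact, connected, oriented topological $4$-manifold with fundamental group $\pi$. Its \emph{mapping class group} is
$$\Gamma(M)=\pi_0\mathrm{Homeo}^+(M,\partial).$$
Let $W$ denote $S^2\times S^2$ minus an open ball. If $\partial M\ne\emptyset$, write $M_k$ for the boundary connected sum of $M$ with $k$ copies of $W$. Homeomorphisms of $M$ extend to $M_k$ by the identity, and we call
$$K(M)=\bigcup_k\ker\bigl(\Gamma(M)\to\Gamma(M_k)\bigr)$$
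the \textbf{stable kernel}.

For simply connected $M$, the group $\Gamma(M)$ is known by work of Freedman, Perron, Quinn and Orson--Powell \cite{FQ,Pe,Q3,GGHKP,OP}, and $K(M)$ is trivial. The situation changes when $\pi\neq1$. Budney and Gabai \cite{BG1,BG2} used barbell diffeomorphisms to construct knotted spanning $3$-disks for the unknot and to show that $\Gamma(S^1\times D^3)$ is not finitely generated. Niu \cite{Niu} and Kim--Nahm--Tatsuoka \cite{KNT} obtained infinite Brunnian families of spanning disks for unlinks from barbells. Further classes that are pseudo-isotopic but not isotopic to the identity are detected in \cite{GN,Cha}, and those of Cha \cite{Cha} include free abelian groups on manifolds with finite fundamental group. All of these are lower bounds. They leave open how large $\Gamma(M)$ can be, and in particular whether infinitely many independent classes can occur when $\pi$ is finite.

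In this paper we prove upper bounds. Recall that a group is \emph{good} if Freedman's disk embedding theorem holds for it. Finite groups and solvable groups are good \cite{FQ,DET}. Our main results are:

\begin{theoremL}\label{thm:A}
Suppose that $\partial M\neq\emptyset$ and that $\pi$ is good.
\begin{enumerate}
\item The group $K(M)$ is nilpotent of class at most two.
\item If $\pi$ is finite, then $K(M)$ is finitely generated.
\item Every element of $K(M)$ is already trivial in $\Gamma(M_1)$. If $M$ has an $S^2\times S^2$ connected summand, then $K(M)=1$.
\end{enumerate}
\end{theoremL}

\begin{theoremL}\label{thm:B}
Let $M$ be a closed oriented topological $4$-manifold with finite fundamental group. Then $\Gamma(M)$ is finitely presented, and in fact of type $F_\infty$. The map from $\Gamma(M)$ to the group of homotopy classes of simple self-equivalences of $M$ has virtually polycyclic kernel, and its image has finite index.
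\end{theoremL}

Theorem~\ref{thm:B} involves no stabilisation and no condition on the intersection form. In high dimensions, such finiteness theorems go back to Sullivan \cite{Su} in the simply connected case; see Bustamante--Krannich--Kupers \cite{BKK} for finite fundamental groups. The high-dimensional proofs need the Cerf and Hatcher--Wagoner classification of pseudo-isotopies, which fails in dimension $4$. The smooth version of Theorem~\ref{thm:B} is false even for simply connected $M$, by Baraglia \cite{Ba} and Konno \cite{Ko}.

For spanning disks we obtain the following.

\begin{corollaryL}\label{cor:C}
We have $K(S^1\times D^3)=\Gamma(S^1\times D^3)$. Any two locally flat spanning $3$-disks for the unknot in $S^4$ that agree near the unknot become topologically isotopic after one connected sum with $S^2\times S^2$, taken near the unknot and away from the disks.
\end{corollaryL}

\begin{remark}
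Theorem~\ref{thm:A} says nothing about the exterior of an unlink with two or more components, whose fundamental group is free and non-abelian. We also do not compute the rank of $K(M)$.
\end{remark}

We describe elements of $K(M)$ by two systems of Whitney disks for one pair of spheres. This picture is due to Quinn \cite{Q3}, and its relation to stable isotopy via the light bulb theorem is due, in the smooth category, to Gabai \cite{Ga2}. Two steps then give finiteness. The first shows that systems with at most two disks suffice. The second applies this generation result again, to the exterior of the two spheres, and shows that what surgery theory cannot see there is accounted for by barbells in $1$-handlebodies.

\medskip
Section~\ref{sec:whitney} passes from stable isotopies to Whitney disks and proves Theorem~\ref{thm:A}(3). Section~\ref{sec:generators} carries out the two steps above. Section~\ref{sec:stable} bounds mapping class groups modulo the stable kernel. Sections~\ref{sec:A} and~\ref{sec:B} finish the proofs.

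\section{From stable isotopies to Whitney disks}\label{sec:whitney}

Until Section~\ref{sec:B}, all $4$-manifolds have non-empty boundary, and the basepoint lies in the boundary component used for stabilisation. Submanifolds are locally flat. We use freely the annulus theorem, straightening of $1$-handles, smoothing away from a point, transversality, and existence and uniqueness of normal bundles \cite[Chapters 8, 9]{FQ}. We also use isotopy extension, fragmentation and local contractibility \cite{EK}.

A \emph{sphere} in a $4$-manifold $N$ is an oriented embedded $2$-sphere with trivial normal bundle. A subset $Z$ is \emph{negligible} if $\pi_1(N\setminus Z)\to\pi_1N$ is an isomorphism. We write $\lambda$ for equivariant intersection numbers and $G$ for the identity component of $\mathrm{Homeo}(N,\partial)$. The subgroup $G_Z\subset G$ consists of the maps isotopic to the identity through homeomorphisms preserving $Z$.

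Two families of spheres $\bA=(A_1,\dots,A_k)$ and $\bB=(B_1,\dots,B_k)$ form a \emph{dual system} if $A_i$ meets $B_i$ transversely in one positive point and there are no other intersections. For $k=1$ we say \emph{dual pair}. A regular neighbourhood of a dual system consists of $k$ copies of $W$. Let $N_\bA$ be the result of surgery on $\bA$. Surgery turns each copy of $W$ into a ball. By the Alexander trick, two homeomorphisms out of $N_\bA$ that agree outside these balls are isotopic. So there are well-defined isotopy classes
$$\varphi_\bA\colon N_\bA\to N_{\varphi\bA},\qquad \kappa(\bA,\bB)\colon N_\bA\to N_\bB .$$
Here $\varphi$ is a homeomorphism of $N$, the map $\varphi_\bA$ agrees with $\varphi$ outside a small neighbourhood of $\bA$, and $\kappa$ is the identity outside a small neighbourhood of $\bA\cup\bB$. The classes $\varphi_\bA$ are compatible with composition, and
\begin{equation}\label{eq:rules}
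\varphi_\bB\,\kappa(\bA,\bB)=\kappa(\varphi\bA,\varphi\bB)\,\varphi_\bA,\qquad \alpha_\bA=1\quad\text{for }\alpha\in G_\bA .
\end{equation}
The second identity follows from isotopy extension in $N\setminus\bA$.

\begin{lemma}\label{lem:change}
Let $(R,S)$ and $(R',S)$ be dual pairs in $N$. There is a homeomorphism $\tau$ of $N$ with $\tau S=S$, $\tau R=R'$ and $\tau_S=1$, which fixes $[S]\in\pi_2N$. It can be chosen to identify given plumbed neighbourhoods of the two pairs.
\end{lemma}
\begin{proof}
After an isotopy preserving $S$, the two neighbourhoods are embeddings of $W$ that agree on the disk bundle over $S$. They induce two embeddings of a $4$-ball in $N_S$, which agree on the $S^1\times D^3$ added by the surgery. An ambient isotopy of $N_S$ carries the first to the second. By pushing the ball around a loop, we may assume that a point of $S^1\times D^3$ has null-homotopic track. The end of this isotopy is the identity on $S^1\times D^3$, and undoing the surgery gives $\tau$.
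\end{proof}

\begin{lemma}\label{lem:rigid}
Let $u\in\mathrm{Homeo}(N,\partial)$ preserve each oriented sphere of a dual system $(\bA,\bB)$ with $k$ pairs.
\begin{enumerate}[label=(\alph*)]
\item If $u_\bB=1$ and $u$ fixes each $[B_i]\in\pi_2N$, then $u\in G$.
\item If $u\in G$, then $u_\bB\in\Gamma(N_\bB)$ becomes trivial after $k$ stabilisations at any one boundary component.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $e_i(W)$ be a neighbourhood of $A_i\cup B_i$ so small that it and its image under $u$ lie inside a larger one, $e_i^+(W)$. Both have complement $S^3\times I$ in $e_i^+(W)$. So there is a homeomorphism supported in $e_i^+(W)$ that carries $ue_i$ to $e_i$. It acts trivially on $H_2(W)$, and is therefore isotopic to the identity \cite{Pe,Q3,OP}. Thus we may assume that $u$ is the identity on each $e_i(W)$.

Now $u_\bB$ fixes $k$ balls and is isotopic to the identity. Relative to the balls it is therefore a product of pushes around loops and of twists about the boundary spheres, because $\pi_1\mathrm{Top}(4)=\pi_1O(4)$ \cite[8.7]{FQ}. A push around a non-trivial loop changes $[B_i]$, since $B_i$ has a dual. So only twists occur. They are trivial in $N$, by rotation of one factor of $S^2\times S^2$.

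(b) Moving the $k$ balls into a collar identifies $N$ with $(N_\bB)_k$. Let $v$ be the stabilisation of $u_\bB$, and apply (a) to $v^{-1}u$.
\end{proof}

We need the light bulb theorem in the following form. Let $(R,S)$ and $(R',S)$ be dual pairs in $N$, with $R$ and $R'$ homotopic and equal near $S$. Let $T$ be the set of involutions in $\pi_1N$. A based homotopy from $R$ to $R'$ has a self-intersection invariant $\mu_3\in\mathbb F_2[T]$. Its class $\mathrm{fq}(R,R')$ modulo $\mu_3(\pi_3N)$ is independent of the homotopy, and vanishes if $R$ and $R'$ are isotopic. On $\pi_3N$, the map $\mu_3$ factors through the Hurewicz surjection onto $H_3(\widetilde N)$. \emph{If $\mathrm{fq}(R,R')=0$, then an isotopy supported away from $S$ carries $R$ to $R'$.} In the smooth category this is due to Gabai \cite{Ga1} and Schneiderman--Teichner \cite[Theorem 1.1 and \S4]{ST}. It holds topologically by Cha--Kim \cite[Theorem C and Corollary I]{CK}, whose smoothing theorem is applied in the exterior of $S$ so that $S$ does not move.

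\begin{lemma}\label{lem:lbt}
Let $Z\subset N$ be a negligible disjoint union of spheres and dual pairs. Let $(R,S)$ and $(R',S)$ be dual pairs in $N\setminus Z$, with $R$ isotopic to $R'$ in $N$. Then some isotopy supported in $N\setminus Z$ and preserving $S$ carries $R$ to $R'$.
\end{lemma}
\begin{proof}
By uniqueness of normal bundles, assume that $R$ and $R'$ agree near $S$. Both have $\lambda=1$ with $S$, so they are homotopic in $N$ relative to their common point on $S$. The components of $Z$ are simply connected, so duality gives $H_3(\widetilde N,\widetilde N\setminus\widetilde Z)=0$. Hence $\pi_2(N\setminus Z)\to\pi_2N$ is injective and $H_3(\widetilde N\setminus\widetilde Z)\to H_3(\widetilde N)$ is onto. So $R$ and $R'$ are homotopic in $N\setminus Z$, and $\mathrm{fq}(R,R')$ has the same target and the same value there as in $N$. That value is zero.
\end{proof}

The double use of the light bulb theorem in the next proof follows \cite[Theorem 2.5]{Ga2}.

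\begin{lemma}\label{lem:dual}
Let $\varphi\in G$, and suppose that $(\bA,\bB)$ and $(\varphi\bA,\bB)$ are dual systems with $k$ pairs. Then
$$m=\kappa(\varphi\bA,\bB)\,\varphi_\bA\,\kappa(\bA,\bB)^{-1}\in\Gamma(N_\bB)$$
becomes trivial after $k$ stabilisations. Suppose moreover that $k=1$, and that some dual pair $w$ misses $\bA\cup\bB$ and the support of an isotopy from the identity to $\varphi$. Then $m=1$.
\end{lemma}
\begin{proof}
There is $\beta\in G_\bB$ with $\beta\varphi\bA=\bA$. Indeed, once $\varphi A_i=A_i$ for $i<j$, we apply Lemma~\ref{lem:lbt} to $\varphi A_j$ and $A_j$, with $S=B_j$ and $Z=\bigcup_{i<j}A_i\cup\bigcup_{i\ne j}B_i$. In the same way there is $\alpha\in G_\bA$ such that $u=\alpha\beta\varphi$ also preserves each $B_i$. By \eqref{eq:rules} we have $m=u_\bB$, so Lemma~\ref{lem:rigid}(b) applies.

For the last claim, run this argument in the complement of a neighbourhood of $w$, and stabilise at the new boundary $3$-sphere. Capping that sphere with a ball after the stabilisation gives back $N_\bB$.
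\end{proof}

The next lemma is the Whitney trick from the proof of the $5$-dimensional $s$-cobordism theorem \cite[7.1]{FQ}, \cite[Chapter 20]{DET}.

\begin{lemma}\label{lem:trick}
Let $Y$ be a $4$-manifold with good fundamental group. Let $P$ and $Q$ each be a negligible disjoint union of spheres and properly embedded disks, with $\partial P\cap\partial Q=\emptyset$. Suppose that the collection of all these spheres and disks has algebraic duals in $\pi_2Y$ on which $w_2$ vanishes.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $P\pitchfork Q$ and that $P\cup Q$ is negligible. Then any disjoint Whitney arcs, pairing points with opposite signs and equal group elements, bound disjoint framed embedded Whitney disks with interiors in $Y\setminus(P\cup Q)$.
\item In general, $P$ can be isotoped to meet $Q$ in the least number of points allowed by $\lambda$.
\end{enumerate}
For smooth data and any fundamental group, (b) holds smoothly after finitely many stabilisations.
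\end{lemma}
\begin{proof}
(a) By negligibility, the algebraic duals are represented by framed immersed geometric duals. Choose immersed Whitney disks, correct their framings by boundary twisting, and tube away their intersections with $P\cup Q$ using the duals. Capped Clifford tori give framed spheres algebraically dual to these disks, with vanishing intersection and self-intersection numbers. The disk embedding theorem now applies in the exterior of $P\cup Q$. Smoothly, this last step is replaced by the Norman trick in new $S^2\times S^2$ summands \cite{Q2}.

(b) Make $P\pitchfork Q$. The kernel of $\pi_1(Y\setminus(P\cup Q))\to\pi_1Y$ is perfect, because of the duals. It is normally generated by the meridians of $P$, and also by those of $Q$. So it is normally generated by finitely many commutators of a meridian of $P$ with a meridian of $Q$. Finger moves of $P$ through $Q$ kill these commutators, and then (a) applies.
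\end{proof}

From now on $N=M_1$, and $(A,B)$ is the standard dual pair in the added copy of $W$. We identify $N_B$ with $M$.

\begin{definition}\label{def:config}
A \emph{configuration} is a sphere $A'$ isotopic to $A$, together with a germ of smooth structure along $A'\cup B$ in which both spheres are smooth and transverse. Its \emph{exterior} is the complement of a small open plumbed neighbourhood of $A'\cup B$. A \emph{Whitney system} $\cW$ for $A'$ is a family of disjoint framed embedded Whitney disks, smooth near their boundaries and with interiors missing $A'\cup B$, that pairs all but one of the points of $A'\cap B$. If $\omega\in G$ performs the Whitney moves on $A'$, we put
$$h(\cW)=\kappa(\omega A',B)\,\omega_{A'}\colon N_{A'}\to M .$$
\end{definition}

By uniqueness of normal bundles, the smooth germ is determined up to isotopy by its restriction to the double points. A configuration with a Whitney system comes from a dual pair by finger moves, so $A'\cup B$ is then negligible. The map $h(\cW)$ is the identity outside a neighbourhood of $A'\cup B\cup\cW$. For a homeomorphism $\theta$ preserving $B$,
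\begin{equation}\label{eq:natural}
h(\theta\cW)=\theta_B\,h(\cW)\,\theta_{A'}^{-1}.
\end{equation}
In particular, $h(\cW)$ is unchanged by ambient isotopies that preserve $A'$ and $B$.

\begin{proposition}\label{prop:normal}
A class $f\in\Gamma(M)$ is trivial in $\Gamma(N)$ if and only if $f=h(\cW)h(\cV)^{-1}$ for two Whitney systems of one configuration $A'$. In that case we may assume that each of $(A',B,\cV)$ and $(A',B,\cW)$ is ambient isotopic to the result of finger moves on $(A,B)$, with the disks that undo them.
\end{proposition}
\begin{proof}
The ``if'' direction is Lemma~\ref{lem:dual}. For the converse, let $u\in G$ be the stabilisation of $f$. We must replace a topological isotopy from the identity to $u$ by one in which $A$ moves generically with respect to $B$.

In a tubular neighbourhood $S^2\times\mathbb R^2$ of $A$, choose a compactly supported smooth flow $p_t$ with $p_tA=S^2\times(t,0)$ for $0\le t\le1$. By fragmentation with respect to the cover $\{N\setminus A,\ N\setminus p_1A\}$, the group $G$ is generated by $G_A$ and $p_1$. Write $u$ as a word in these generators. The initial subwords carry $A$ to spheres $A=A_0,A_1,\dots,A_r=A$.

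\emph{Step 1: we may assume that every $A_j$ is transverse to $B$.} Call a point of $A_j$ \emph{ordinary} if, near that point, each $A_l$ either coincides with $A_j$ or is absent. The frontier of $A_j\cap A_l$ in $A_j$ is nowhere dense. By invariance of domain, ordinary points are therefore open and dense in $A_j$. Suppose that $B$ meets $A_0,\dots,A_{j-1}$ transversely in ordinary points. Then $B$ is already transverse to $A_j$ near these spheres. By an isotopy supported away from them, make $B$ transverse to $A_j$, and slide the new intersections along $A_j$ to ordinary points. For $j=0$ only the sliding is needed, so the whole isotopy preserves $A$. We apply its inverse to the spheres $A_j$ instead of moving $B$. Fix a chart at each point of each $A_j\cap B$, using the standard chart for $A\cap B$.

\emph{Step 2: the passage between consecutive spheres.} Two consecutive spheres are equal, or are $\varphi A$ and $\varphi p_1A$ for some $\varphi\in G$. We make $\varphi^{-1}B$ smooth near $S^2\times[0,1]\times0$, by an ambient isotopy that preserves $A$ and $p_1A$. First, uniqueness of normal bundles makes the chosen charts smooth and makes $\varphi^{-1}B$ a union of fibres near these two spheres. Next, relative transversality puts $\varphi^{-1}B$ in the form $L\times(-\epsilon,\epsilon)$ near $S^2\times[0,1]\times 0$, where $L$ is a locally flat $1$-manifold in $S^2\times\mathbb R$. Finally, a $3$-dimensional isotopy makes $L$ smooth, with Morse height function. These changes replace $\varphi$ by some $\varphi'$ with $\varphi'\in\varphi G_A$ and $\varphi'p_1\in\varphi p_1G_A$. The family $\varphi'p_tA$ is smooth and generic with respect to $B$. So it is a sequence of finger moves, Whitney moves, and ambient isotopies preserving $B$.

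\emph{Step 3: reordering.} A Whitney move followed by a finger move can be done in the other order, since the two guiding arcs in the intermediate configuration can be made disjoint. Putting all finger moves first gives
$$\psi'u=\beta\psi\alpha,\qquad \alpha\in G_A,\quad\beta\in G_B,$$
where $\psi$ and $\psi'$ perform finger moves on $(A,B)$. Let $A'=\psi'A$. Let $\cW$ be the system undoing $\psi'$, and let $\cV$ be the image under $\beta$ of the system undoing $\psi$. By \eqref{eq:rules}, $h(\cW)h(\cV)^{-1}=u_B=f$.
\end{proof}

\begin{proposition}\label{prop:one}
If $\pi$ is good and $M$ contains a dual pair, then $\Gamma(M)\to\Gamma(M_1)$ is injective.
\end{proposition}
\begin{proof}
Write an element of the kernel as $h(\cW)h(\cV)^{-1}$ as in Proposition~\ref{prop:normal}, and let $Y$ be the exterior of the configuration. Finger arcs miss a dual pair by general position. So $Y$ contains dual pairs $w=(a,b)$ and $w'=(a',b')$, both isotopic in $N$ to the given pair in $M$, with $w\cap\cV=\emptyset$ and $w'\cap\cW=\emptyset$. By Lemma~\ref{lem:trick}(b), we may isotope $w$ and $\cV$ together in $Y$ so that $(a,b')$ is a dual pair.

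Lemma~\ref{lem:change} gives a homeomorphism $\tau$ supported in $Y$ with $\tau a=a$, $\tau b=b'$ and $\tau_a=1$, which fixes $[a]$. Let $Z$ be $A'$ or $B$. By Lemma~\ref{lem:lbt}, there is an isotopy of $N\setminus Z$ that preserves $a$ and whose end $\rho$ carries $b'$ to $b$. Lemma~\ref{lem:rigid}(a), applied to $\rho\tau$ and the pair $w$ in $N_Z$, shows that $\tau_Z=1$. By \eqref{eq:natural}, $h(\tau\cV)=h(\cV)$. The system $\tau\cV$ misses $a\cup b'$.

Repeat this argument, now keeping $b'$ fixed and changing $a$ to $a'$. We obtain a system $\cV'$ that misses $w'$ and has $h(\cV')=h(\cV)$. Since $\cW$ also misses $w'$, the last part of Lemma~\ref{lem:dual} gives $h(\cW)=h(\cV')$.
\end{proof}

Each $M_k$ with $k\geq1$ contains a dual pair, so Proposition~\ref{prop:one} proves Theorem~\ref{thm:A}(3). For good $\pi$, Proposition~\ref{prop:normal} therefore describes all of $K(M)$.

\section{Two-finger generators and barbells}\label{sec:generators}

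In this section $\pi$ is good. We recall one fact about barbells from \cite{BG1}. Two disjoint spheres $S,S'$ and an arc joining them determine a \textbf{barbell map}, supported in a regular neighbourhood of their union. If a disk meets $S$ once and misses $S'$ and the arc, then the barbell map changes its relative homotopy class by $\pm g[S']$. Here $g\in\pi$ is determined by the arc, and every $g$ occurs.

For each finite multiset $F$ of $n$ elements of $\pi$, choose disjoint arcs from $A$ to $B$ representing them. Finger moves along these arcs give a configuration $A_F$ with exterior $Y_F$. Let $\cV_F=(V_1,\dots,V_n)$ be the Whitney system that undoes them. Let $R_F$ be a regular neighbourhood of the union of $A$, $B$ and the arcs, containing $A_F\cup\cV_F$. Surgery on either $A_F$ or $B$ turns $R_F$ into a $1$-handlebody.

The disks $V_i$ have disjoint dual spheres $S_i\subset R_F\cap Y_F$. To construct $S_i$, take two adjacent, oppositely oriented parallel copies of $B$ that miss the fingers. Remove their intersections with $A_F$ by tubing them together along an arc in $A_F$ that runs out to a corner of $V_i$, goes around it, and returns. Then $S_i$ meets $V_i$ once and misses the other disks. It is a compression of the Clifford torus at that corner. So it is homologous to that torus in $\widetilde Y_F$, and it is null-homotopic in $N$.

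\begin{lemma}\label{lem:standard}
Let $\cW$ be a Whitney system for a configuration $A'$. There are a multiset $F$, depending only on $A'$, and a homeomorphism $\theta$ of $N$ carrying $(A_F,B,\cV_F)$ to $(A',B,\cW)$, with the following properties: $\theta$ is smooth near $A_F\cup B$, it acts trivially on $\pi_2N$, and $\theta_B=1$.
\end{lemma}
\begin{proof}
The Whitney moves turn $A'$ into a dual $A''$ of $B$. Lemma~\ref{lem:change} gives a homeomorphism carrying $(A,B)$ to $(A'',B)$. It fixes $[B]$, it fixes $[A]=[A'']$, and it acts trivially on their orthogonal complement $\pi_2(N_B)$. So it acts trivially on $\pi_2N$. The pair $(A',\cW)$ is recovered from $A''$ by finger moves. Up to ambient isotopy preserving both spheres, these moves are determined by the homotopy classes of their arcs in the complement of $A''\cup B$, that is, by elements of $\pi$. These elements can be read off from the negative points of $A'\cap B$.
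\end{proof}

We identify $N_{A_F}$ with $M$ using $h(\cV_F)$. A homeomorphism $\theta$ that preserves $A_F$ and $B$ then induces two classes in $\Gamma(M)$, which we write as $\theta_A$ and $\theta_B$. Let $\Theta_F$ be the group of those $\theta$ that also have the three properties in Lemma~\ref{lem:standard}. By that lemma, $\Theta_F$ acts transitively on the Whitney systems of $A_F$. By \eqref{eq:natural}, $h(\theta\cV_F)=\theta_A^{-1}$ for $\theta\in\Theta_F$. Hence
$$K_F:=\{h(\cW):\cW\text{ is a Whitney system for }A_F\}=\{\theta_A:\theta\in\Theta_F\}$$
is a subgroup of $K(M)$.

\begin{proposition}\label{prop:two}
The group $K(M)$ is generated by the subgroups $K_F$ with $|F|\le2$.
\end{proposition}
\begin{proof}
Let $K'$ be the subgroup they generate. Call two Whitney systems \emph{adjacent} if they share all but at most two disks. If $\cV$ and $\cW$ are adjacent, then $h(\cW)h(\cV)^{-1}\in K'$: do the Whitney moves on the shared disks and apply Lemma~\ref{lem:standard}. We show by induction on $n$ that $h(\cW)h(\cV)^{-1}\in K'$ for any two systems with $n$ disks.

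\emph{Step 1: matching the boundary arcs.} By an \emph{arc system} we mean $n$ disjoint Whitney arcs on $A'$ and $n$ on $B$, joining the same pairs of cancelling double points. Adjacency of arc systems is defined as for disks. We claim that, up to isotopy, any two arc systems are joined by a chain of adjacencies.

Any two pairings differ by transpositions of points with the same sign and group element. A transposition involves at most two pairs, which can be rejoined in the complement of the other arcs. So we may assume that the pairings agree. The arc systems then differ by a pure mapping class on each of the two marked spheres. Place the arcs of one system $x$ along a line. Each of Artin's generators $\sigma$ of the pure mapping class group is a twist about a curve that meets at most two of these arcs, so $\sigma^{\pm1}x$ is adjacent to $x$. The group preserves adjacency, so the whole orbit of $x$ is joined to $x$. This proves the claim.

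Every adjacency of arc systems lifts to an adjacency of Whitney systems. To see this, do the Whitney moves on the $n-2$ disks to be kept, and apply Lemma~\ref{lem:trick}(a) to the two new pairs of arcs. By general position, the two new disks miss the fingers that reverse those Whitney moves. Thus we may assume that $V_i$ and $W_i$ have the same boundary arcs for every $i$.

\emph{Step 2: sharing a disk.} We work in the exterior $Y$. By Lemma~\ref{lem:standard}, the disks $W_i$ have dual spheres $S_i$ as above. Since $S_i$ is homologous to a Clifford torus at a corner of $W_i$, the number $\lambda(V_1,S_1)$ lies in $\pm\pi$, and $\lambda(V_1,S_j)=0$ for $j\geq2$. A barbell map on $S_1$ and $S_j$ moves only $W_1$ and $W_j$. By a choice of its arc and its sign, it changes $\lambda(V_1,W_j)$ by any prescribed element of $\pm\pi$. After a chain of adjacencies we may therefore assume that $\lambda(V_1,W_j)=0$ for all $j\ge2$.

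Lemma~\ref{lem:trick}(b) applies to $P=V_1$ and $Q=W_2\cup\dots\cup W_n$, with the $S_i$ as algebraic duals. So after an isotopy of $\cV$ in $Y$, the family $(V_1,W_2,\dots,W_n)$ is a Whitney system. It is adjacent to $\cW$ and shares the disk $V_1$ with $\cV$. Do the Whitney move on $V_1$ and apply the induction hypothesis.
\end{proof}

Let $C\subset\Gamma(M)$ be the subgroup generated by homeomorphisms supported in $1$-handlebodies $\natural_r S^1\times D^3\subset\Int M$.

\begin{lemma}\label{lem:C}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The subgroup $C$ is abelian and normal. If $\pi$ is finite, then the normal closure in $\Gamma(M)$ of a finite subset of $C$ is finitely generated.
\item For every $1$-handlebody $H\subset\Int M$, the map $K(M\setminus\Int H)\to K(M)$ is onto. In particular, $K(M)$ centralises $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Normality is clear, and any two $1$-handlebodies can be made disjoint. An orientation-preserving embedding of a $1$-handlebody is determined up to isotopy by a group element and one of two framings for each handle. So for finite $\pi$, each generator of $C$ has finitely many conjugates.

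(b) Write $f\in K(M)$ as $h(\cW)h(\cV)^{-1}$. By general position, we can isotope $H$ in $M=N_B$ so that it lies in $N\setminus(A'\cup B\cup\cV\cup\cW)$. Now apply Lemma~\ref{lem:dual} in $N\setminus\Int H$.
\end{proof}

Extension by the identity gives two homomorphisms $f\mapsto f_A$ and $f\mapsto f_B$ from $\Gamma(Y_F)$ to $\Gamma(M)$. The manifold $Y_F$ has the good fundamental group $\pi$, so everything proved so far applies to it. This gives the key comparison.

\begin{proposition}\label{prop:barbell}
For each $F$ there is a subgroup $C_F\subset C$, normal in $\Gamma(M)$, such that
$$f_A\equiv f_B \pmod{C_F}\qquad\text{for all }f\in K(Y_F).$$
If $\pi$ is finite, then $C_F$ is finitely generated.
\end{proposition}
\begin{proof}
Write $Y=Y_F$. Let $D=(D_1,\dots,D_n)$ be the disks $V_i\cap Y$, with dual spheres $S_i$. By \eqref{eq:natural}, $f_A=f_B$ whenever $f$ is supported away from $D$.

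We apply Proposition~\ref{prop:two} to $Y$ in place of $M$, and mark the resulting objects with a star. Thus $N^*$ is the stabilisation of $Y$. For each multiset $F^*$ with $|F^*|\le2$, we have spheres $A^*,B^*\subset N^*$, with exterior $Y^*$, disks $\cV^*=(V_j^*)$, dual spheres $S_j^*$ and neighbourhood $R^*$. We choose the finger arcs so that $R^*$ misses $D$ and the $S_i$. It is enough to treat the generators
$$f=h(\theta\cV^*)=\theta_{A^*}^{-1},\qquad\theta\in\Theta_{F^*}.$$

For each $i$, $j$ and $g\in\pi$, fix a barbell map $\tau_{ijg}$ of $Y^*$ on the spheres $S_j^*$ and $S_i$, whose arc represents $g$, misses $\cV^*$ and crosses $\partial R^*$ once. It changes the class of $V_j^*$ by $\pm g[S_i]$. It fixes the other disks of $\cV^*$ and the classes of all the spheres $S_l$ and $S_l^*$.

Intersection numbers in $Y^*$ between spheres and the disks $\theta^{-1}D_l$ can be computed in $N^*$. There $\theta$ acts trivially on $\pi_2$, and $S_j^*$ is null-homotopic. Hence
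$$\lambda(S_i,\theta^{-1}D_l)=\delta_{il},\qquad\lambda(S_j^*,\theta^{-1}D_l)=0 .$$
So some product $\tau$ of the maps $\tau_{ijg}^{\pm1}$ satisfies $\lambda(\tau V_j^*,\theta^{-1}D_l)=0$ for all $j$ and $l$. The families $\tau\cV^*$ and $\theta^{-1}D$ are each negligible in $Y^*$, since each has geometric duals. The classes $[S_j^*]$ and $[S_i]$ are algebraic duals for their union. By Lemma~\ref{lem:trick}(b), the Whitney system $\theta\tau\cV^*$ can be isotoped off $D$. Therefore
$$f'=h(\theta\tau\cV^*)=\tau_{B^*}\,\tau_{A^*}^{-1}\,f\ \in\Gamma(Y)$$
is supported away from $D$. Here the second equality uses \eqref{eq:natural} and $\theta_{B^*}=1$. Thus $f'_A=f'_B$.

Let $E\subset\Gamma(Y)$ be the set of all classes $(\tau_{ijg})_{A^*}$ and $(\tau_{ijg})_{B^*}$, over all $F^*$ with $|F^*|\le2$. Let $C_F$ be the normal closure in $\Gamma(M)$ of $\{e_A,e_B:e\in E\}$. We have shown that $f_A\equiv f_B$ modulo $C_F$.

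It remains to see that $C_F\subset C$. Either surgery turns $R^*$ into a $1$-handlebody. So each $e\in E$ is supported in a regular neighbourhood in $Y$ of the union of some $S_i$ and a graph. We may take this neighbourhood thin, and the graph transverse to $\partial R_F$. Now $S_i$ lies in $R_F$, and either surgery turns $R_F$ into a $1$-handlebody in $M$. Adding a neighbourhood of the graph gives another $1$-handlebody, so $e_A,e_B\in C$. If $\pi$ is finite, then $E$ is finite, and Lemma~\ref{lem:C}(a) shows that $C_F$ is finitely generated.
\end{proof}

\section{Mapping classes modulo the stable kernel}\label{sec:stable}

Let $\Psi(M)\subset\Gamma(M)$ consist of the classes that are topologically pseudo-isotopic to the identity. We use two known results.

The first concerns the Hatcher--Wagoner obstruction $\Sigma$, a homomorphism from the smooth pseudo-isotopies of a smooth $4$-manifold to $\Wh_2(\pi)$ \cite{HW}. Gabai \cite[Theorem 2.5]{Ga2} shows that if $\Sigma$ vanishes, then the end of the pseudo-isotopy becomes isotopic to the identity after connected sum with copies of $S^2\times S^2$. By Lemma~\ref{lem:rigid}(b), it then lies in the stable kernel.

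The second is Quinn's controlled $h$-cobordism theorem \cite[Theorem 2.1.1 and \S3]{Q1}, \cite[7.2]{FQ}, in the form given by its proof. Let $V$ be a compact smooth $5$-dimensional cobordism that is a product along its side. Suppose that $V$ has a map to a compact manifold, over which it is a $(\delta,1)$-connected $(\delta,h)$-cobordism for all $\delta>0$. Then for each $\epsilon>0$ there are a smooth handle decomposition of $V$ with only $2$- and $3$-handles, and a topological isotopy of the middle level that makes the belt and attaching spheres a dual system, such that the arcs of the product structure obtained by cancelling the handles have images of diameter less than $\epsilon$.

The idea of combining this theorem with local contractibility comes from \cite[Chapter 8]{FQ}.

\begin{proposition}\label{prop:wh}
For any $\pi$, the image of $\Psi(M)$ in $\Gamma(M)/K(M)$ is a subquotient of $\Wh_2(\pi)$.
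\end{proposition}
\begin{proof}
Let $X$ be a connected sum of copies of $S^2\times S^2$ and at most one $E_8$-manifold, chosen so that $M\#X$ is smoothable \cite[8.6]{FQ}. By Freedman's classification, $X\#(-X)$ is a connected sum of copies of $S^2\times S^2$. So $\Gamma(M)/K(M)$ injects into $\Gamma(M\#X)/K(M\#X)$, and we may assume that $M$ is smooth.

Let $\Phi$ be a topological pseudo-isotopy from the identity to $f$. Apply Quinn's theorem to $V=M\times I$, with its standard smooth structure and the control map $\mathrm{pr}_M\circ\Phi^{-1}$. We obtain a middle level $L$ containing smooth families of spheres $\bA$ and $\bB$, with $L_\bA=M\times0$ and $L_\bB=M\times1$. We also obtain a homeomorphism $\varphi$ of $L$, isotopic to the identity, such that $(\varphi\bA,\bB)$ is a dual system. The end $g$ of the resulting product structure represents $\kappa(\varphi\bA,\bB)\varphi_\bA$. The map $f^{-1}g$ is $\epsilon$-close to the identity. For small $\epsilon$, local contractibility shows that $g$ is isotopic to $f$.

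By the last sentence of Lemma~\ref{lem:trick}, for some $k$ there is a smooth isotopy of $L_k$ whose end $\varphi'$ makes $(\varphi'\bA,\bB)$ a dual system. The manifold $L_k$ is the middle level of $M_k\times I$. Cancelling the handles smoothly gives a smooth pseudo-isotopy of $M_k$ with end $g'=\kappa(\varphi'\bA,\bB)\varphi'_\bA$. By Lemma~\ref{lem:dual}, $g$ and $g'$ agree after further stabilisation.

Let $\mathcal P$ be the direct limit of the groups of smooth pseudo-isotopies of the $M_k$, under extension by the identity. Both $\Sigma$ and the end map to $\varinjlim\Gamma(M_k)$ are homomorphisms on $\mathcal P$. By Gabai's theorem, the end map vanishes on $\ker\Sigma$. So its image is a quotient of a subgroup of $\Wh_2(\pi)$. We have shown that this image contains the image of $\Psi(M)$.
\end{proof}

Let $\mathcal T(M)\subset\Gamma(M)$ be the subgroup acting trivially on $\pi_1M$ and $\pi_2M$. It contains $K(M)$. Recall that virtually polycyclic groups are finitely generated, and that they are closed under subgroups, quotients and extensions.

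\begin{proposition}\label{prop:torelli}
If $\pi$ is finite, then $\mathcal T(M)/K(M)$ is virtually polycyclic.
\end{proposition}
\begin{proof}
The group $\mathcal T(M)$ acts trivially on $H_2(\widetilde M)$, and through a finite group on $H_3(\widetilde M)\cong\widetilde H^0(\partial\widetilde M)$. A subgroup of finite index therefore acts trivially on $H_*(\widetilde M)$, and so acts nilpotently on the finitely generated groups $\pi_iM$ \cite{DZ}. Thus the action of $\mathcal T(M)$ on $\pi_{\le4}M$ is through a virtually polycyclic group.

Give $(M,\partial M)$ the homotopy type of a finite $4$-dimensional CW pair. Filter the kernel of the action on $\pi_{\le4}M$ by the condition of being homotopic to the identity, relative to $\partial M$, on the $i$-skeleton. The term with $i=1$ has finite index. For $i=2,3,4$, difference cochains show that the $i$th quotient is a subquotient of the finitely generated abelian group $C^i(M,\partial M;\pi_iM)$. The last term consists of the classes homotopic to the identity relative to $\partial M$.

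A homotopy from such a class to the identity defines an element of the simple structure group $\mathcal S_\partial(M\times I)$. This element is additive under composition, and if it vanishes then the class lies in $\Psi(M)$. The group $\mathcal S_\partial(M\times I)$ is polycyclic by the $5$-dimensional surgery exact sequence, because $L_6^s(\Z\pi)$ is finitely generated \cite{Wa}.

Finally, $\Wh_2(\pi)$ is a quotient of the finitely generated abelian group $K_2(\Z\pi)$ \cite{Ku}, and Proposition~\ref{prop:wh} applies.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

Part (3) was proved in Section~\ref{sec:whitney}.

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)]
Let $\theta\in\Theta_F$ and $\varphi\in K(M)$. After an isotopy preserving $A_F$ and $B$, we may assume that $\theta$ preserves $Y_F$. Conjugation by $\theta$ then preserves $K(Y_F)$. The complement of $R_F$ in $N$ is the complement of a $1$-handlebody in $M$. So Lemma~\ref{lem:C}(b) gives $f\in K(Y_F)$, supported away from $R_F$, with $f_A=f_B=\varphi$. Applying Proposition~\ref{prop:barbell} to $\theta f\theta^{-1}$ gives
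$$\theta_A\,\varphi\,\theta_A^{-1}\equiv\theta_B\,\varphi\,\theta_B^{-1}=\varphi\pmod C .$$
The classes $\theta_A$ generate $K(M)$, so $[K(M),K(M)]\subset C$. By Lemma~\ref{lem:C}(b), this commutator subgroup is central in $K(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2)]
There are finitely many multisets $F$ with $|F|\le2$. By Proposition~\ref{prop:two}, it is enough to show that $K_F$ is finitely generated for each of them. Recall that $K_F$ is the image of the homomorphism $\theta\mapsto\theta_A$ on $\Theta_F$, and that $\theta_A$ is unchanged by isotopies preserving $A_F$ and $B$. We pass to smaller and smaller subgroups of $\Theta_F$, losing finitely many generators each time. Put $P=A_F\cap B$.

\emph{Step 1: the action on the two spheres.} Let $\mathfrak B\subset\mathrm{Mod}(A_F,P)\times\mathrm{Mod}(B,P)$ consist of the pairs of mapping classes that induce the same permutation of $P$ and preserve signs and group elements. This subgroup has finite index, so it is finitely generated. We claim that the image of $\Theta_F\to\mathfrak B$ has finite index.

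By Lemmas~\ref{lem:trick}(a) and~\ref{lem:standard}, $\Theta_F$ acts transitively on isotopy classes of arc systems. It is therefore enough to realise a finite-index subgroup of the stabiliser of the arcs of $\cV_F$. Each sphere carries at most two arcs and one further marked point. So the Dehn twists about the boundaries of neighbourhoods of the arcs generate an abelian subgroup of finite index in this stabiliser.

We realise the square of each such twist. Choose coordinates $\mathbb R^3\times\mathbb R$ around the corresponding finger arc, in which $A$ and $B$ are the planes $\mathbb R^2\times0\times\{\mp1\}$ and the finger move takes place in $\{|x|<1\}$. The double rotation loop in $SO(2)$ is null-homotopic in $SO(3)$. So there are based loops $s\mapsto\gamma_z(s)\in SO(3)$, with $1\le s\le2$, that equal the double rotation for $z$ near $-1$, and are constant for $z$ near $1$ and for large $|z|$. Define
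$$\theta(x,z)=(\gamma_z(|x|)\,x,\ z)\quad\text{for }1\le|x|\le2,$$
and let $\theta$ be the identity elsewhere. This map lies in $G_B$ and preserves $A_F$, so it belongs to $\Theta_F$. It induces the squared twist on $A_F$ and the identity on $B$. Twists on $B$ are realised in the same way. This proves the claim, so the image of $\Theta_F$ in $\mathfrak B$ is finitely generated.

\emph{Step 2: the action on the normal bundles.} An element with trivial image in $\mathfrak B$ can be isotoped to be the identity on both spheres and near $P$. On such elements, the normal derivative is a homomorphism to the finitely generated abelian group $H^1(A_F,P)\oplus H^1(B,P)$. An element of its kernel can be isotoped to be supported in $Y_F$.

\emph{Step 3: elements supported in $Y_F$.} The elements of $\Theta_F$ supported in $Y_F$ form a subgroup $\Theta'$ of $\Gamma(Y_F)$. It acts trivially on $\pi_1Y_F=\pi$ and on the image of $\pi_2Y_F$ in $\pi_2N$. By Mayer--Vietoris, the kernel of $\pi_2Y_F\to\pi_2N$ is carried by the boundary of the lifted plumbing. The lifts of these elements fix that boundary pointwise, since they fix the classes of the lifts of $B$. So $\Theta'$ acts on the finitely generated group $\pi_2Y_F$ through a finitely generated abelian group. By Proposition~\ref{prop:torelli}, applied to $Y_F$, the quotient $\Theta'/(\Theta'\cap K(Y_F))$ is virtually polycyclic.

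\emph{Step 4: conclusion.} By Steps 1--3, $K_F$ is generated by finitely many elements together with the classes $f_A$ for $f\in\Theta'\cap K(Y_F)$. Each such $f$ has $f_B=1$, so $f_A\in C_F$ by Proposition~\ref{prop:barbell}. These classes thus form a subgroup of the finitely generated abelian group $C_F$. Hence $K_F$ is finitely generated.
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\mathcal E$ be the group of homotopy classes of simple self-equivalences of $M$, and let $M^\circ$ be $M$ minus an open ball.

By Theorem~\ref{thm:A}, the group $K(M^\circ)$ is finitely generated and nilpotent. By Proposition~\ref{prop:torelli}, $\mathcal T(M^\circ)$ is therefore virtually polycyclic. A homeomorphism of $M$ homotopic to the identity can be isotoped to fix the ball. After pushing the ball around a loop, it acts trivially on $\pi_1$ and $\pi_2$. So the kernel of $\Gamma(M)\to\mathcal E$ lies in the image of $\mathcal T(M^\circ)$, and is virtually polycyclic.

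The group $\mathcal E$ acts on the simple structure set $\mathcal S(M)$. The stabiliser of the basepoint consists of the classes of homeomorphisms, and it contains the image of $\Gamma(M)$ with index at most two. Since $\pi$ is good, there is a surgery exact sequence \cite[11.3]{FQ}
$$L_5^s(\Z\pi)\longrightarrow\mathcal S(M)\longrightarrow H^4(M;\Z)\oplus H^2(M;\Z/2)\longrightarrow L_4^s(\Z\pi).$$
The group $L^s_5(\Z\pi)$ is finite \cite{Wa}, and the signature detects the summand $H^4(M;\Z)$. So $\mathcal S(M)$ is finite, and the image of $\Gamma(M)$ has finite index in $\mathcal E$.

Bustamante, Krannich and Kupers \cite{BKK} prove that the group of homotopy classes of simple self-equivalences of a finite complex with finite fundamental group is commensurable, up to finite kernel, with an arithmetic group. The manifold $M$ has the simple homotopy type of such a complex. Arithmetic groups are of type $F_\infty$, and hence so are $\mathcal E$ and its subgroups of finite index. Virtually polycyclic groups are also of type $F_\infty$, and this property is closed under extensions. So $\Gamma(M)$ is of type $F_\infty$, and in particular finitely presented.
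\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The exterior of the unknot is $M=S^1\times D^3$. It is aspherical and its boundary carries $\pi_1$, so every $f\in\Gamma(M)$ is homotopic to the identity relative to $\partial M$. The topological structure set $\mathcal S_\partial(S^1\times D^4)$ is trivial \cite[Essay V, Appendix C]{KS}, so $f\in\Psi(M)$. Since $\Wh_2(\Z)=0$ \cite{HW}, Proposition~\ref{prop:wh} gives $f\in K(M)$.

By the topological Schoenflies theorem, cutting $M$ along a spanning disk gives a $4$-ball. By the Alexander trick, any two spanning disks that agree near the unknot therefore differ by some $f\in\Gamma(M)$. By Theorem~\ref{thm:A}(3), $f$ is trivial in $\Gamma(M_1)$.
\end{proof}

\end{document}
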